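# Summable critical points and regular fixed points of the Ruelle operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational map with a summable critical point is never structurally stable. Nothing is assumed about the closure of the critical orbit or about the other critical points. We obtain transversality for any number of summable points, also for transcendental meromorphic functions with finitely many singular values. We further show that, for a rational map other than a flexible Lattès map, an integrable fixed point of the Ruelle operator whose $\bar\partial$-derivative is a measure vanishes almost everywhere on the Julia set.

## Introduction and main statement

Makienko [Mak] proved that a rational map with a summable critical point $c$ is unstable under any one of four additional conditions. With $X_c$ the closure of the orbit of the critical value, these are: $c\notin X_c$; $X_c$ does not separate the plane; $X_c$ has zero area; $c$ lies on the boundary of a Fatou component. We show that no additional condition is needed.

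**Definition.** A map $R$ is of *finite type* if it is rational of degree $d\ge2$, or transcendental meromorphic on $\mathbb C$ with finitely many singular values. Let $S$ be the set of its finite singular values. If $R$ is rational and $R(\infty)\neq\infty$, we add $R(\infty)$ to $S$.

The set $S$ is finite and nonempty. On a disc in $\mathbb C\setminus S$, all branches of $R^{-1}$ are univalent and take finite values.

**Definition.** Put $W(z)=1+|z|\log^+|z|$ and $a_n(v)=1/(R^n)'(v)$. A point $v\in\mathbb C$ is *summable* if its orbit stays in $\mathbb C$, contains no critical point, and
$$\sum_{n\ge0}W(R^n(v))\,|a_n(v)|<\infty .$$
For rational $R$ we also require $v\ne R(\infty)$. A critical point $c\in J(R)$ of a rational map is *summable* if $R(c)$ is summable in some Möbius coordinate.

When $\infty$ is fixed, this is the condition of [Mak]. In a generic coordinate it also follows from the spherical condition used in [Lev2] and [Ast]:
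$$\sum_{n\ge0}\bigl(1+|R^n(v)|^2\bigr)|a_n(v)|<\infty. \tag{1}$$

**Definition.** A *deformation* of $R$ is a holomorphic family of meromorphic maps $R_t=\psi_t\circ R\circ\omega_t^{-1}$, defined for small $|t|$. Here $\psi_t,\omega_t$ are quasiconformal homeomorphisms of $\mathbb C$ that depend holomorphically on $t$, and $\psi_0=\omega_0=\mathrm{id}$.

A deformation moves the singular values by $\psi_t$ and preserves the multiplicities of critical points. A rational map is called *unstable* if it is not structurally stable in $\mathrm{Rat}_d$.

**Theorem A.**

1. *Every rational map with a summable critical point is unstable. It is not even $J$-stable.*
2. *Let $R$ be of finite type and not a flexible Lattès map. Let $v_1,\dots,v_r$ be distinct summable points. Then for every $(b_1,\dots,b_r)\in\mathbb C^r$ there is a deformation with*
$$\lim_{n\to\infty}\frac{\frac{d}{dt}\big|_{t=0}R_t^n(\psi_t(v_i))}{(R^n)'(v_i)}=b_i,\qquad i=1,\dots,r. \tag{2}$$
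3. *Let $v$ be a summable singular value of a transcendental map of finite type. Then $v$ is active in some deformation: there is no neighborhood of $t=0$ on which the functions $t\mapsto R_t^n(\psi_t(v))$ are all defined and form a normal family.*

By [ABF], the deformation in part 3 is not $J$-stable at $t=0$.

The closest earlier results are due to Levin and Astorg, following [Lev1], [Av] and [Mak].

- Levin [Lev2], [Lev3] proved transversality for polynomials. For rational maps he assumed that the union of the $\omega$-limit sets is a *C-compact*, meaning that continuous functions on it are uniform limits of rational functions. He also needed a condition on Herman rings. The paper [Lev3] further covers maps all of whose critical points in $J(R)$ are summable.
- Astorg [Ast] observed that absence of invariant line fields can replace C-compactness. Under C-compactness he proved instability for Epstein's finite type maps, a class wider than ours. For earlier transcendental results see [DMS], [MaS] and [UZ].

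Theorem A applies, for example, to one summable critical point with a dense orbit when nothing is known about the other critical points.

Let $J_R$ denote the space of invariant Beltrami differentials supported on $J(R)$.

**Corollary A.** *Let $R$ be rational of degree $d$ and not a flexible Lattès map. Let $c_1,\dots,c_r$ be distinct critical points whose critical values satisfy (1) in a generic coordinate. Then the functionals*
$$\ell_i(u)=\sum_{n\ge0}\frac{u(R^n(c_i))}{(R^n)'(R(c_i))}$$
*are linearly independent on $T_R\mathrm{Rat}_d$, and $\dim J_R\le 2d-2-r$.*

Our second theorem does not involve summability. It concerns the Ruelle operator on $L^1(\mathbb C)$,
$$R^*\phi(z)=\sum_{R(y)=z}\frac{\phi(y)}{R'(y)^2}.$$

**Definition.** A locally integrable function $\phi$ is *regular* if $\bar\partial\phi=\pi\nu_\phi$ in the sense of distributions, for a locally finite complex measure $\nu_\phi$. We call $\nu_\phi(\{p\})$ the *residue* of $\phi$ at $p$.

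**Theorem B.** *Let $R$ be rational and not a flexible Lattès map. Then every regular fixed point $\phi\in L^1(\mathbb C)$ of $R^*$ vanishes almost everywhere outside the periodic Siegel discs and Herman rings. In particular, $\phi=0$ almost everywhere on $J(R)$.*

Both exceptions are necessary. A flexible Lattès map has a rational fixed point. On a rotation domain with linearizing coordinate $w$, the differential $b(|w|)\,dw^2/w^2$, with $b$ a smooth bump function, gives a smooth fixed point when spread along the cycle. Levin [Lev3] treated fixed points for which $\nu_\phi$ is supported on a C-compact in $J(R)$. See also [CM1].

**Corollary B.** *Let $R$ be rational, and let $\nu\neq0$ be a complex measure on $\mathbb C$ with $\int(1+|z|^2)\,d|\nu|<\infty$. Suppose that $\int\zeta\,d\nu=\int\eta\,d\nu$ for all continuous vector fields $\zeta,\eta$ on the sphere with $\zeta\circ R=R'\eta$. Then $R$ is unstable.*

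This is the invariance property of the $(-1,1)$-automorphic measures with eigenvalue $1$ of Cabrera and Makienko. Instability was obtained for such measures in [CMP] under a Mergelyan-type condition, and in [CM2] for weakly dissipative maps. Corollary B uses neither hypothesis.

The passage from a linear relation to a fixed point of $R^*$ is Levin's idea [Lev1], also used in [Mak]. Lemma 3 is the known equality case of Thurston's contraction principle ([DH]; [Mak], where Epstein is credited). Proposition 6 adapts the construction of inverse branches in Pesin theory [Led] and McMullen's blow-up of line fields [McM]. The new steps are the following. A residue created at a singular value forces $R$ to be non-injective on $\{\phi\neq0\}$, and this non-injectivity supplies the expansion needed for the blow-up. Theorem B uses, in addition, an almost periodicity argument.

## Proof of Theorem A

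We write $m$ for Lebesgue measure. We use the following known facts ([MSS], [McM, Chapter 4], [McS], [Man]).

- A structurally stable rational map is $J$-stable, and nearby maps are conjugate to it by a holomorphic motion of the sphere.
- A map that is $J$-stable in $\mathrm{Rat}_d$ is not a Lattès map, and has no indifferent cycles and no Herman rings. In a holomorphic family through such a map, the iterates of a holomorphically moving critical value form a normal family near the base parameter.

### Deformations

The Beltrami operator $B_R\mu=(\mu\circ R)\,\overline{R'}/R'$ on $L^\infty(\mathbb C)$ is dual to $R^*$. As in [Mak], put
$$\gamma_a(z)=\frac{a(a-1)}{z(z-1)(z-a)}=\frac{a-1}{z}-\frac{a}{z-1}+\frac1{z-a},\qquad F_\mu(a)=-\frac1\pi\int\mu\,\gamma_a\,dm .$$
It is classical that $\|\gamma_a\|_1\le CW(a)$, that $F_\mu$ is continuous, and that $\bar\partial F_\mu=\mu$. Moreover, $F_\mu$ is the derivative at $t=0$ of the quasiconformal map $f^{t\mu}$ that has dilatation $t\mu$ and fixes $0,1,\infty$.

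Take $\mu\in L^\infty(\mathbb C)$ and polynomials $p,q$ of degree at most one. We call
$$\xi=F_\mu+p,\qquad \chi=F_{B_R\mu}+q$$
an *admissible pair*. These pairs form a vector space, and $\xi,\chi=O(W)$. Put
$$\psi_t=(\mathrm{id}+tp)\circ f^{t\mu},\qquad \omega_t=(\mathrm{id}+tq)\circ f^{tB_R\mu}.$$
The maps $\psi_t\circ R$ and $\omega_t$ have the same dilatation, so $R_t=\psi_t\circ R\circ\omega_t^{-1}$ is a deformation. This is the standard construction, as in [EL]. Differentiating $R_t\circ\omega_t=\psi_t\circ R$ at $t=0$ gives
$$\dot R=\xi\circ R-R'\chi. \tag{3}$$

**Lemma 1.** *For this deformation and a summable point $v$, the limit in (2) exists and equals*
$$L_v(\xi,\chi)=\sum_{n\ge0}a_n(v)\,(\xi-\chi)(R^n(v)).$$

*Proof.* Let $z_n=R^n(v)$, and let $\dot z_n$ be the numerator in (2). Then $\dot z_0=\xi(v)$, and (3) gives
$$\dot z_{n+1}=\xi(z_{n+1})+R'(z_n)\bigl(\dot z_n-\chi(z_n)\bigr).$$
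By induction, $a_n\dot z_n=\sum_{j<n}a_j(\xi-\chi)(z_j)+a_n\xi(z_n)$. Summability shows that the series converges and the last term tends to zero. ∎

### Regular functions

By Weyl's lemma, on a disc $\Delta$ with $|\nu_\phi|(\Delta)<\infty$ a regular function has the form
$$\phi(z)=\int_\Delta\frac{d\nu_\phi(a)}{z-a}+\text{a holomorphic function}. \tag{4}$$
In particular, $\phi\in L^{3/2}_{\rm loc}$. For a univalent map $g$ we write $\phi_g=(\phi\circ g)(g')^2$.

**Lemma 2.**

1. *If $\phi$ is regular near $p$ with residue $b$, then $s\,\phi(p+sz)\to b/z$ in $L^1_{\rm loc}(\mathbb C)$ as $s\to0$, $s\in\mathbb C\setminus\{0\}$.*
2. *Let $\phi_j$ be regular on a disc $\Delta$, with $\|\phi_j\|_{L^1(\Delta)}$ and $|\nu_{\phi_j}|(\Delta)$ bounded. Then a subsequence converges in $L^1_{\rm loc}(\Delta)$ and almost everywhere. If $|\nu_{\phi_j}|(\Delta)\to0$, the limit is holomorphic.*
3. *A regular function is approximately differentiable almost everywhere. If $\|\phi_j\|_{L^1(\Delta)}\to0$ and $|\nu_{\phi_j}|(\Delta)\to0$, then the approximate derivatives of $\phi_j$ tend to zero in measure on compact subsets of $\Delta$.*
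4. *If $\phi$ is regular and $g$ is a univalent branch of $R^{-1}$ on $\Delta$, then $\phi_g$ is regular. Its measure $\nu_{\phi_g}$ is the image under $R$ of the restriction of $\nu_\phi/R'$ to $g(\Delta)$.*

*Proof.* 1. By (4),
$$s\,\phi(p+sz)=\int\frac{d\nu_\phi(a)}{z-(a-p)/s}+O(s)$$
on bounded sets. The $L^1$ norm of $1/(z-w)$ on a fixed disc is bounded in $w$ and tends to $0$ as $w\to\infty$. Apply dominated convergence.

2. The map $a\mapsto 1/(z-a)$ is continuous from $\overline\Delta$ to $L^1(\Delta)$. So the integrals in (4) lie in a compact subset of $L^1(\Delta)$. The holomorphic parts are bounded in $L^1$, hence form a normal family. The last assertion is Weyl's lemma.

3. The Cauchy transform of a finite measure $\nu$ is approximately differentiable almost everywhere. The set where its approximate derivative exceeds $T$ in norm has area at most $C\|\nu\|/T$. This is the Calderón–Zygmund theorem in the form [APR, Theorem 1.2]. Apply it to (4), and use Cauchy's estimates for the holomorphic parts.

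4. For a test function $f$ on $\Delta$, put $\tilde f=(fg')\circ g^{-1}$. A change of variable gives $\int\phi_g\,\bar\partial f\,dm=\int\phi\,\bar\partial\tilde f\,dm$, which is the assertion. ∎

### Ruelle operator

In this subsection $\phi\in L^1(\mathbb C)$ is a fixed point of $R^*$. We put $E=\{\phi\ne0\}$ and $\sigma=|\phi|\,m$.

**Lemma 3.** *The measure $\sigma$ is $R$-invariant. For almost every $y\in E$ we have $R(y)\in E$ and*
$$\phi(y)=k(y)\,\phi(R(y))\,R'(y)^2,\qquad 0<k(y)\le1. \tag{5}$$
*For almost every $z\in E$, the numbers $k(y)$, $y\in E\cap R^{-1}(z)$, have sum $1$.*

*Proof.* We have $|\phi(z)|\le\sum_{R(y)=z}|\phi(y)|\,|R'(y)|^{-2}$, and both sides have integral $\|\phi\|_1$. So equality holds almost everywhere, which is the invariance of $\sigma$. Equality in the triangle inequality means that each nonzero term $\phi(y)/R'(y)^2$ is a positive multiple of the sum $\phi(z)$. ∎

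**Definition.** The fixed point $\phi$ *splits* if $k<1$ on a subset of $E$ of positive area.

If $\phi$ does not split, almost every point of $E$ has exactly one preimage in $E$. The zero function does not split.

**Lemma 4.** *Let $\nu$ be a complex measure on $\mathbb C$ with $\int W\,d|\nu|<\infty$. Suppose $\int(\xi-\chi)\,d\nu=0$ for every admissible pair. Then $\phi=\int\gamma_a\,d\nu(a)$ is an integrable regular fixed point of $R^*$, and $\nu_\phi=\nu$.*

*Proof.* The bound on $\|\gamma_a\|_1$ gives $\phi\in L^1$. Pairs with $\mu=0$ give $\int d\nu=\int a\,d\nu(a)=0$. Hence $\phi(z)=\int d\nu(a)/(z-a)$, and $\nu_\phi=\nu$. Pairs with $p=q=0$ give, by Fubini's theorem, $\int\phi\,(\mu-B_R\mu)\,dm=0$ for every $\mu\in L^\infty$. Thus $R^*\phi=\phi$. ∎

The next proposition says that a fixed point which does not split cannot create residues.

**Proposition 5.** *Let $\phi$ be a regular fixed point that does not split, and let $\nu=\nu_\phi$ satisfy $\int|R'|^{-1}d|\nu|<\infty$. Let $v\in\mathbb C$, with $v\neq R(\infty)$ if $R$ is rational. Then*
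$$\nu(\{v\})=\sum_{y\in Y}\frac{\nu(\{y\})}{R'(y)},\qquad Y=\{y\in\mathbb C:\ R(y)=v,\ R'(y)\ne0\}. \tag{6}$$

*Proof.* For a branch $g$ of $R^{-1}$ on a disc $\Delta$, put $A_g=\{z\in\Delta: g(z)\in E\}$. Since $\phi$ does not split, $\phi_g=1_{A_g}\phi$. If $\Delta\cap S=\emptyset$, the countably many sets $A_g$ partition $E\cap\Delta$ up to a null set.

For $y\in Y$, let $g_y$ be the branch near $v$ with $g_y(v)=y$. By Lemma 2(4), the residue of $\phi_{g_y}$ at $v$ is $\nu(\{y\})/R'(y)$. Put $b=\nu(\{v\})$. If $b=0$, then $|\phi_{g_y}|\le|\phi|$ and Lemma 2(1) show that all these residues vanish, so (6) holds.

Assume $b\ne0$. For $w\neq v$ close to $v$, the disc $\Delta_w=B(w,|w-v|/2)$ misses $S$. For a collection $\mathcal G$ of branches on $\Delta_w$, put
$$A_{\mathcal G}=\bigcup_{g\in\mathcal G}A_g,\qquad \alpha(w,\mathcal G)=\frac{m(A_{\mathcal G})}{m(\Delta_w)}.$$
For the collection of all branches, $\alpha\to1$ as $w\to v$, by Lemma 2(1).

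**Claim.** *As $w\to v$, $\min(\alpha,1-\alpha)\to0$ uniformly in $\mathcal G$.*

*Proof of the claim.* Take any $w_j\to v$ and any collections $\mathcal G_j$, and put $s_j=w_j-v$. The series $\sum_{g\in\mathcal G_j}\phi_g$ converges in $L^1(\Delta_{w_j})$ to $1_{A_{\mathcal G_j}}\phi$. By Lemma 2(4), this function is regular, and its measure has total variation at most
$$\int_{\{y:\ 0<|R(y)-v|<2|s_j|\}}|R'|^{-1}\,d|\nu|.$$
This tends to $0$, because the domains of integration shrink to the empty set.

The rescaled functions
$$\Phi_j(z)=s_j\,(1_{A_{\mathcal G_j}}\phi)(v+s_jz),\qquad z\in B(1,1/2),$$
have the same total variations and are bounded in $L^1$. By Lemma 2(1) and (2), along a subsequence $s_j\phi(v+s_jz)\to b/z$ and $\Phi_j\to\Phi$ almost everywhere, with $\Phi$ holomorphic. Then $\Phi\cdot(\Phi-b/z)=0$, so $\Phi\equiv0$ or $\Phi\equiv b/z$. Accordingly $\alpha(w_j,\mathcal G_j)$ tends to $0$ or to $1$ along this subsequence. This proves the claim.

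Thus, for $w$ near $v$, no collection has $\alpha\in[1/10,9/10]$, while the full collection has $\alpha>9/10$. If each single branch had $\alpha<1/10$, adding branches one at a time would produce a value in $[1/10,1/5]$. So there is a unique branch $g^w$ on $\Delta_w$ with $\alpha>9/10$.

If $w'$ is close enough to $w$, the sets $A_{g^w}$ and $A_{g^{w'}}$ meet in positive area. Preimages in $E$ are unique, so the two branches agree on $\Delta_w\cap\Delta_{w'}$. Therefore the $g^w$ define one holomorphic branch $g$ of $R^{-1}$ on a punctured disc about $v$.

The branch $g$ is injective, so it extends univalently across $v$, with a value $y\in\overline{\mathbb C}$. Its inverse $R$ is then univalent near $y$. We have $y\ne\infty$: in the transcendental case $\infty$ is an essential singularity, and in the rational case $R(\infty)\neq v$. Hence $y\in Y$ and $g=g_y$.

On more than nine tenths of each small $\Delta_w$ we have $\phi_{g_y}=\phi$. For any other $y'\in Y$ and $w$ close to $v$, we have $\phi_{g_{y'}}=0$ on the same set. By Lemma 2(1), the residues of these functions at $v$ are $b$ and $0$ respectively. This is (6). ∎

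**Proposition 6.** *Let $\phi$ be a regular fixed point that splits. Then there are a disc $D$ meeting $J(R)$ and a zero-free holomorphic function $H$ on $D$ such that $\phi/H>0$ almost everywhere on $D$.*

*Proof.* Normalize $\sigma$ to be a probability measure. Choose a random backward orbit $(x_n)_{n\ge0}$ as follows. The point $x_0$ has law $\sigma$, and $x_{n+1}=y\in E\cap R^{-1}(x_n)$ with probability $k(y)$. By (5) and a change of variable, $x_1$ also has law $\sigma$. So this Markov chain is stationary, and the theorems of Birkhoff and Poincaré apply to its shift. Put
$$\rho(z)=\operatorname{dist}(z,S),\qquad \delta_n=|(R^n)'(x_n)|^{-1},\qquad \varepsilon_n=\delta_n/\rho(x_n).$$

*Step 1: an orbit with $\sum\varepsilon_n<\infty$.* We have $\varepsilon_{n+1}/\varepsilon_n=\Lambda(x_{n+1})$, where
$$\Lambda(y)=\frac{\rho(R(y))}{|R'(y)|\,\rho(y)}.$$
Fix two distinct points of $\mathbb C$ with the same image under $R$. The inverse branch on $B(R(y),\rho(R(y)))$ that sends $R(y)$ to $y$ omits one of them. Koebe's one-quarter theorem therefore gives $\Lambda(y)\le C(1+|y|)/\rho(y)$.

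This bound is uniform away from $S$, and $\phi\in L^{3/2}_{\rm loc}$. Hence $\log^+\Lambda\in L^1(\sigma)$. By Birkhoff's theorem, the limits
$$\lambda=\lim\frac1n\log\varepsilon_n\in[-\infty,\infty),\qquad \kappa=\lim\frac1n\sum_{j=1}^n\bigl(1-k(x_j)\bigr)$$
exist almost surely. The mean of $\kappa$ is $\int(1-k)\,d\sigma$, which is positive because $\phi$ splits.

Let $\theta=\phi/|\phi|$ on $E$ and $\theta=0$ elsewhere. By the theorems of Lebesgue and Egorov, almost all of $E$ is covered by countably many sets $K$ with two properties:

- $|\phi|$ and $\rho$ are bounded below on $K$ by a positive constant;
- the mean of $|\theta-\theta(x)|$ over $B(x,s)$ tends to $0$ as $s\to0$, uniformly in $x\in K$.

Apply Poincaré recurrence to the intersections of these sets with the members of a countable base of $\mathbb C$. Almost surely there are such a set $K$ and an infinite set $N$ of integers such that $x_n\in K$ for $n\in N$, and $x_n\to x_0$ along $N$.

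Fix an orbit with all these properties and with $\kappa>0$. By (5),
$$\delta_n^2=\frac{|\phi(x_0)|}{|\phi(x_n)|}\prod_{j=1}^nk(x_j)\le\frac{|\phi(x_0)|}{|\phi(x_n)|}\,e^{-\kappa n+o(n)}.$$
Taking $n\in N$, we find that $\delta_n\to0$ along $N$ and that $\lambda\le-\kappa/2$. Since $\lambda$ is a limit over all $n$, it follows that $\sum_{n\ge0}\varepsilon_n<\infty$.

*Step 2: univalent pullbacks.* Let $h_n$ be the inverse branch on $B(x_n,\rho(x_n))$ with $h_n(x_n)=x_{n+1}$. By Koebe's distortion theorem there is an absolute constant $C_0\ge1$ such that
$$\Bigl|\log\bigl|h_n'(w)/h_n'(x_n)\bigr|\Bigr|\le C_0\frac{|w-x_n|}{\rho(x_n)}\qquad\text{for }|w-x_n|\le\rho(x_n)/2 .$$
Choose $s>0$ with $4C_0s\sum\varepsilon_n\le1$, and let $D=B(x_0,s)$. We show by induction that $g_n=h_{n-1}\circ\dots\circ h_0$ is defined on $D$ and satisfies
$$\delta_n/2\le|g_n'|\le2\delta_n. \tag{7}$$
This holds for $g_0=\mathrm{id}$. If it holds for all $j\le n$, then $|g_j-x_j|\le2s\varepsilon_j\rho(x_j)\le\rho(x_j)/2$ on $D$. So $g_{n+1}$ is defined, and
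$$\bigl|\log(|g_{n+1}'|/\delta_{n+1})\bigr|\le2C_0s\sum\varepsilon_j\le1/2<\log2 .$$

For large $n\in N$, the set $g_n(D)$ is compactly contained in $D$. Hence $D$ contains a repelling periodic point of $R$, and so meets $J(R)$.

*Step 3: blow-up.* By (7) and the choice of $K$, along $N$ we have
$$\int_D|\theta\circ g_n-\theta(x_n)|\,dm\le\frac4{\delta_n^2}\int_{B(x_n,2s\delta_n)}|\theta-\theta(x_n)|\,dm\to0 .$$
Pass to a subsequence on which the integrand on the left tends to $0$ almost everywhere, and on which $\theta(x_n)(g_n'/\delta_n)^2$ converges locally uniformly. The limit $H$ is holomorphic, with $1/4\le|H|\le4$.

For almost every $z\in D$ we have $g_n(z)\in E$ for large $n$ in this subsequence. By Lemma 3, $\phi(z)$ is then a positive multiple of $\theta(g_n(z))\,g_n'(z)^2$. In the limit, $\theta(z)=H(z)/|H(z)|$. ∎

**Corollary 7.** *Let $\phi$ be a regular fixed point. Then $R$ is a flexible Lattès map in each of the following cases:*

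1. *$R$ is rational and $\phi\ne0$ almost everywhere;*
2. *$\phi$ splits and $\nu_\phi$ is purely atomic.*

*Proof.* 1. Almost every point has $d\geq2$ preimages in $E$, so $\phi$ splits. Almost every point is recurrent, because $\sigma$ is finite, invariant and equivalent to $m$. By the classification of Fatou components, a nonempty Fatou set contains an open set of non-recurrent points. So $J(R)=\overline{\mathbb C}$.

By (5), $\bar\phi/|\phi|$ is an invariant line field. By Proposition 6 it equals $\bar H/|H|$ on a disc. A rational map with an invariant line field of this form on an open subset of its Julia set is a flexible Lattès map [McM, Lemma 3.16].

2. Take $D$ and $H$ from Proposition 6. Call $p\in\mathbb C$ *covered* if $p=R^n(y)$ for some $n$ and some $y\in D$ with $(R^n)'(y)\ne0$. By Lemma 3, near a covered point $\phi$ is almost everywhere a positive multiple of a zero-free holomorphic function. The argument of $s\phi(p+sz)$ therefore tends to a constant as $s\downarrow0$. By Lemma 2(1), the residue at $p$ is zero.

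At most four points are not covered. To see this we use two classical consequences of Nevanlinna's theory ([Ber], [Hay]).

- A family of meromorphic functions on a disc is normal if there are five values that none of its members takes at a simple point.
- A transcendental meromorphic function on $\mathbb C$ takes every value, with at most four exceptions, at infinitely many simple points.

If all iterates are meromorphic on $D$, the first statement applies, since $D$ meets $J(R)$. Otherwise $R$ is transcendental and some $R^n$ has a pole $y_0\in D$. A small punctured neighborhood of $y_0$ contains no critical point of $R^n$, and its image contains a punctured neighborhood of $\infty$. Then the second statement applies.

So $\nu_\phi$ has finite support, and $\phi$ is a nonzero meromorphic function on $\mathbb C$. The function $k$ in (5) is now meromorphic and positive almost everywhere, hence constant. By Lemma 3, almost every point has exactly $1/k$ preimages. Thus $R$ is rational, and case 1 applies. ∎

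### Ruelle–Poincaré series

*Proof of Theorem A, part 2.* By Lemma 1, it suffices to show that $L_{v_1},\dots,L_{v_r}$ are linearly independent on admissible pairs. Suppose $\sum\lambda_iL_{v_i}=0$ with some $\lambda_i\ne0$. Put
$$\nu=\sum_{i=1}^r\lambda_i\sum_{n\ge0}a_n(v_i)\,\delta_{R^n(v_i)},\qquad \phi=\sum_{i=1}^r\lambda_i\sum_{n\ge0}a_n(v_i)\,\gamma_{R^n(v_i)},$$
where $\delta_z$ is the Dirac mass at $z$. By Lemma 4, $\phi$ is a regular fixed point with $\nu_\phi=\nu$.

The identity $a_n(v)/R'(R^n(v))=a_{n+1}(v)$ shows that $\int|R'|^{-1}d|\nu|<\infty$. It also shows that the image of $\nu/R'$ under $R$ is $\nu-\sum\lambda_i\delta_{v_i}$. This holds even if the orbits meet or are finite. So at $v=v_i$ the two sides of (6) differ by $\lambda_i$.

By Proposition 5, $\phi$ splits. By Corollary 7(2), $R$ is a flexible Lattès map, contrary to the assumption. ∎

*Proof of parts 1 and 3.* Let $v$ be the summable critical or singular value, and suppose the assertion fails. Then $R$ is not a Lattès map. By part 2 there is a deformation for which the functions $G_n(t)=R_t^n(\psi_t(v))$ satisfy $a_n(v)G_n'(0)\to1$. By our supposition, they are defined and form a normal family near $0$.

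Since $a_n(v)W(G_n(0))\to0$, we get a contradiction once we show that $|G_n'(0)|\le CW(G_n(0))$ along a subsequence. If $G_n(0)$ has a bounded subsequence, this follows from Marty's criterion. So suppose $G_n(0)\to\infty$.

If $R$ is rational, then $\infty$ is a fixed point, and it is not indifferent. An orbit in $J(R)$ cannot converge to an attracting point. It cannot converge to a repelling point without landing on it. So this case does not occur.

If $R$ is transcendental, the $G_n$ omit $\infty$, and so they tend to $\infty$ uniformly near $0$. Harnack's inequality for the positive harmonic functions $\log|G_n|$ gives $|G_n'(0)|\le C|G_n(0)|\log|G_n(0)|$ for large $n$. ∎

*Proof of Corollary A.* Choose the coordinate so that the orbits of the $c_i$ avoid $\infty$ and $R(\infty)$ is not a critical value. Let $Q$ be the denominator of $R$. Then $T_R\mathrm{Rat}_d=\{P/Q^2:\deg P\le2d\}$. Its elements are $O(1+|R|^2)$, so the series $\ell_i$ converge by (1). For the vectors (3) we have $\ell_i(\dot R)=L_{R(c_i)}(\xi,\chi)$.

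Suppose $\sum\lambda_i\ell_i=0$. The functionals $L_v$ for distinct $v$ were shown above to be independent. Hence $\sum_{R(c_i)=v}\lambda_i=0$ for each critical value $v$. The terms with $n\ge1$ therefore cancel, leaving $\sum\lambda_iu(c_i)=0$ for all $u$. The values $u(c_i)$ can be prescribed freely, so all $\lambda_i=0$.

Now let $F=F_\mu+p$, where $\mu\in J_R$ and $p$ is a polynomial of degree at most two. Then $u=F\circ R-R'F$ is a tangent vector, and each $\ell_i(u)$ telescopes to $0$.

If $u=0$, then $F$ vanishes on the repelling cycles in $\mathbb C$, hence on $J(R)\cap\mathbb C$. So $\mu=\bar\partial F=0$ almost everywhere on $J(R)$, and then $p=0$. Thus $(\mu,p)\mapsto u$ is injective, and $\dim J_R+3\le2d+1-r$. ∎

**Remark 8.** Let $R(z)=\lambda e^z$ and $v=0$. Here $R^n(0)\,a_n=a_{n-1}$ and $\log^+|R^n(0)|\le|R^{n-1}(0)|+C$. So summability is just the condition $\sum|a_n|<\infty$.

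Each $R_t$ is a universal covering of a punctured plane, hence affinely conjugate to some $\lambda(t)e^z$. Differentiating shows that the limit (2) is $(\lambda'(0)/\lambda)\sum a_n$. By Theorem A, whenever $\sum_{n\ge0}1/(R^n)'(0)$ converges absolutely, its sum is nonzero and $\lambda$ is a bifurcation parameter of the exponential family.

## Proof of Theorem B

We keep the notation $E$ and $\sigma$, and write $\nu=\nu_\phi$. By Poincaré recurrence, $\sigma$ gives no mass to the part of the Fatou set outside the periodic rotation domains. It remains to show that $E_0=E\cap J(R)$ has zero area. Assume that $m(E_0)>0$.

By Corollary 7(1), $\mathbb C\setminus E$ has positive area. Let $p$ be one of its density points. Choose $\epsilon>0$ so small that $E_0\setminus B(p,10\epsilon)$ has positive area. Put
$$A=B(p,\epsilon)\setminus E,\qquad h(z)=\frac1\pi\int_A\frac{dm(w)}{z-w}.$$
The function $h$ is continuous on the sphere, belongs to $W^{1,3}_{\rm loc}$, and satisfies $\bar\partial h=1_A$. It is holomorphic off $\overline{B(p,\epsilon)}$. Moreover,
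$$h'(z)\ne0\qquad\text{for }z\in\mathbb C,\ |z-p|\ge10\epsilon, \tag{8}$$
because there $(z-p)^2/(z-w)^2$ has positive real part for all $w\in A$. We shall contradict (8) by proving that $\partial h=0$ almost everywhere on $E_0$.

Let $M=\sup|h|$, and define
$$\mathcal K=\bigl\{u\in L^2(\sigma):\ |u|\le M,\ \ u\phi\text{ is regular},\ \ |\nu_{u\phi}|\le M|\nu|\bigr\}.$$
By Lemma 2(3), each $u=(u\phi)/\phi$ in $\mathcal K$ is approximately differentiable almost everywhere on $E$. For elements of $\mathcal K$, the symbols $\partial u$ and $\bar\partial u$ denote approximate derivatives.

**Lemma 9.** *The set $\mathcal K$ is convex, balanced and compact in $L^2(\sigma)$. So are its subsets*
$$\mathcal K'=\{u\in\mathcal K:\ \bar\partial u=0\text{ a.e. on }E_0\},\qquad \mathcal K''=\{u\in\mathcal K:\ \partial u=0\text{ a.e. on }E_0\}.$$
*The functions $h\circ R^n$, $n\ge0$, belong to $\mathcal K'$.*

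*Proof.* All three sets are clearly convex and balanced. The inequality $|\nu_{u\phi}|\le M|\nu|$ passes to distributional limits, so $\mathcal K$ is closed. By Lemma 2(2), every sequence $u_j$ in $\mathcal K$ has a subsequence for which $u_j\phi$ converges almost everywhere. By bounded convergence, this subsequence converges in $L^2(\sigma)$. So $\mathcal K$ is compact.

To see that $\mathcal K'$ and $\mathcal K''$ are closed, let $u_j\to u$ with all $u_j$ in one of these sets, and fix a disc $\Delta$. Write $\nu_{u_j\phi}=\tilde u_j\nu$ and $\nu_{u\phi}=\tilde u\nu$, with $|\tilde u_j|,|\tilde u|\le M$. These measures converge as distributions, so $\tilde u_j\to\tilde u$ weakly in $L^2(\Delta,|\nu|)$.

By Mazur's lemma, after replacing the $u_j$ by convex combinations of tails of the sequence, this convergence is strong. Lemma 2(3) now applies to $(u_j-u)\phi$. Almost everywhere on $E$, the approximate derivative $\nabla$ satisfies
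$$\phi\,\nabla(u_j-u)=\nabla\bigl((u_j-u)\phi\bigr)-(u_j-u)\nabla\phi .$$
Hence $\nabla u_j\to\nabla u$ locally in measure on $E\cap\Delta$. This proves closedness.

Finally, $h_n=h\circ R^n$ is continuous, is bounded by $M$, and belongs to $W^{1,3}_{\rm loc}$. Its derivative $\bar\partial h_n=(1_A\circ R^n)\overline{(R^n)'}$ vanishes almost everywhere on $E$, by Lemma 3. Since $\phi\in L^{3/2}_{\rm loc}$, mollifying $h_n$ justifies the product rule
$$\bar\partial(h_n\phi)=\pi h_n\nu+\phi\,\bar\partial h_n=\pi h_n\nu .$$
The weak and approximate derivatives of $h_n$ agree almost everywhere. So $h_n\in\mathcal K'$. ∎

**Lemma 10.** *If $e\in\mathcal K'$ and $|e|\circ R=|e|$ almost everywhere with respect to $\sigma$, then $e\in\mathcal K''$.*

*Proof.* Let $I_1,\dots,I_l$ be disjoint Borel subsets of $\mathbb R$ such that the sets $X_j=\{z\in E_0:|e(z)|\in I_j\}$ have positive area. Each $X_j$ is forward invariant up to a null set. By (5), the restriction of $\bar\phi/|\phi|$ to $X_j$ extends by pullback to a nonzero element of $J_R$ supported on $\bigcup_nR^{-n}(X_j)$. These supports are essentially disjoint. So $l\le\dim J_R\le2d-2$, by the case $r=0$ of Corollary A.

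Consequently $|e|$ takes only finitely many values on $E_0$, apart from a null set. An approximate derivative vanishes almost everywhere on each level set. Thus, almost everywhere on $E_0$,
$$0=\partial(e\bar e)=\bar e\,\partial e+e\,\overline{\bar\partial e}=\bar e\,\partial e .$$
This gives $\partial e=0$ where $e\ne0$. The same holds almost everywhere on the level set $\{e=0\}$. ∎

*End of the proof of Theorem B.* The operator $Uu=u\circ R$ is an isometry of $L^2(\sigma)$. By Lemma 9, the orbit $\{U^nh\}$ is precompact. Hence $U^{n_j}h\to h$ for some $n_j\to\infty$. It follows that $U$ is unitary on the closed linear span of this orbit. On that span, the strong closure $G$ of $\{U^n:n\ge0\}$ is a compact abelian group. Also $gh\in\mathcal K'$ for every $g\in G$.

For a character $\tau$ of $G$, put
$$e_\tau=\int_G\overline{\tau(g)}\,gh\,dg,$$
where $dg$ is Haar probability measure. Lemma 9 gives $e_\tau\in\mathcal K'$. Since $Ue_\tau=\tau(U)e_\tau$, Lemma 10 gives $e_\tau\in\mathcal K''$.

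Choose nonnegative trigonometric polynomials $P_j$ on $G$, of integral one, that concentrate at the identity. The functions $\int_GP_j(g)\,gh\,dg$ lie in $\mathcal K$ and converge to $h$. Each is a finite linear combination of the $e_\tau$, and so lies in $\mathcal K''$. Since $\mathcal K''$ is closed, $h\in\mathcal K''$. This contradicts (8). ∎

*Proof of Corollary B.* Suppose $R$ is structurally stable, and let $(\xi,\chi)$ be an admissible pair. The corresponding deformation is conjugate to $R$ by a holomorphic motion of the sphere. The derivative $F$ of this motion at $t=0$ is a continuous vector field, and $\dot R=F\circ R-R'F$. By (3),
$$(\xi-F)\circ R=R'\,(\chi-F).$$
The functions $\xi$ and $\chi$ are $O(W)$, so they too are continuous vector fields on the sphere. The hypothesis therefore gives $\int(\xi-\chi)\,d\nu=0$.

Lemma 4 now yields a regular fixed point $\phi$ with $\nu_\phi=\nu$. The map $R$ is not a Lattès map and has no rotation domains. So $\phi=0$ by Theorem B. Then $\nu=0$, a contradiction. ∎
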